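\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\tX}{\widetilde X}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Cr}{\operatorname{cr}}
\newcommand{\Fill}{\operatorname{fill}}
\newcommand{\sub}{\operatorname{sub}}
\newcommand{\fan}{\operatorname{fan}}
\newcommand{\oct}{\operatorname{oct}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}

\begin{document}
\title{Volume densities of alternating links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the volume per crossing of hyperbolic alternating links converges whenever their diagrams converge locally. We also prove the Volume Density Conjecture of Champanerkar, Kofman and Purcell, which identifies the limit when the diagrams approach a biperiodic link. Both results come from an averaged estimate on pleated checkerboard surfaces.
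\end{abstract}

\maketitle

\section{Introduction}

The hyperbolic structure on a link complement is the solution to a global system of equations, and it is hard to tell how far the effect of a change to the diagram will spread. Champanerkar, Kofman and Purcell conjectured that, for large alternating diagrams that are almost everywhere periodic, the periodic pattern alone determines the volume per crossing \cite{ckp:biperiodic}. This is known as the Volume Density Conjecture. We prove it here.

\begin{theorem}\label{thm:main}
Let $\LL$ be a biperiodic alternating link with hyperbolic quotient link $L\subset T^2\times(-1,1)$. Let $K_i\subset S^3$ be hyperbolic alternating links that F\o lner converge almost everywhere to $\LL$. Then
\[ \lim_{i\to\infty}\frac{\vol(K_i)}{\Cr(K_i)}=\frac{\vol(L)}{\Cr(L)}. \]
\end{theorem}

Here $\vol$ is the volume of the complement and $\Cr$ is the number of crossings. The other terms are defined below. The limit exists even without periodicity.

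\begin{theorem}\label{thm:local}
Let $K_i\subset S^3$ be hyperbolic alternating links with $\Cr(K_i)\to\infty$, whose reduced alternating diagrams converge locally. Then $\vol(K_i)/\Cr(K_i)$ converges.
\end{theorem}

Interleaving two sequences shows that the limit depends only on the limiting local statistics. Behind both theorems is a stability property of volume. We write $v_3\approx1.01494$ for the volume of the regular ideal tetrahedron.

\begin{theorem}\label{thm:stable}
For each $\epsilon>0$ there is an $r$ with the following property. Let $K,K'\subset S^3$ be hyperbolic links with reduced alternating diagrams of at most $n$ crossings. If the diagrams agree outside sets of crossings $A$ and $A'$, then
\[ |\vol(K)-\vol(K')|\leq \epsilon n+4v_3\big(|N_r(A)|+|N_r(A')|\big). \]
\end{theorem}

The diagrams must alternate everywhere, including on $A$ and $A'$. For example, the closure of an alternating braid followed by its inverse is an unlink, although its diagram alternates except along two seams.

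\subsection{Alternating diagrams}
We use diagrams on $S^2$ for links in $S^3$, and diagrams on $T^2$ for links in $T^2\times(-1,1)$. Call an alternating diagram \emph{admissible} if its regions are discs, no two regions share more than one edge, the four regions at each crossing are distinct, and the link is hyperbolic. A reduced alternating diagram of a hyperbolic link in $S^3$ is admissible \cite{menasco}.

At each crossing, list the regions anticlockwise as $F_1,F_2,F_3,F_4$, so that the overstrand separates $F_1$ from $F_2$. The list is unique up to a shift by two. Two diagrams \emph{agree outside} $A$ and $A'$ if there is a bijection between their remaining crossings, and between the regions incident to these, that respects the lists.

Two crossings are at distance one if they share a region. We let $N_r(A)$ be the set of crossings within distance $r$ of $A$. When the regions have a bounded number of sides, $|N_r(A)|$ is at most a constant times $|A|$.

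\subsection{Convergence of diagrams}

\begin{define}
A sequence of diagrams \emph{converges locally} if, for each $r$, the isomorphism type of the ball of radius $r$ about a uniformly random crossing converges in distribution. Isomorphisms must respect the lists of regions, and the limit must be a probability distribution.
\end{define}

This is convergence in the sense of Benjamini and Schramm \cite{bs}.

A \emph{biperiodic alternating link} $\LL\subset\RR^2\times(-1,1)$ has a reduced alternating diagram invariant under a lattice $\ZZ^2$ of translations. Write $L_m$ for its quotient by $m\ZZ^2$, and $L=L_1$. If $L$ is hyperbolic, the regions are discs and the diagram is weakly prime, as in \cite{ckp:biperiodic}. So the diagram of $L_m$ is admissible for large $m$.

\begin{define}
Links $K_i$ \emph{F\o lner converge almost everywhere} to $\LL$ if there are finite induced subgraphs $G_i$ of the projection graph of $\LL$ such that $G_i$ occurs, as a plane graph, in a reduced alternating diagram of $K_i$, and
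\[ |\partial G_i|/|G_i|\to0, \qquad |G_i|/\Cr(K_i)\to1. \]
Here $|\cdot|$ counts vertices, and $\partial G_i$ consists of the vertices with a neighbour outside $G_i$.
\end{define}

The definition in \cite{ckp:biperiodic} places further conditions on how the $G_i$ exhaust the plane. We do not need them.

\subsection{Volume density}
Lackenby showed that the volume of an alternating link lies between two linear functions of its twist number \cite{lackenby:volume}. This determines volume density only up to a bounded factor. To our knowledge, Theorem~\ref{thm:main} was previously known for two biperiodic links, in each case under a further hypothesis on the diagrams: the square weave \cite{ckp:maximal} and the triaxial link \cite{ckp:biperiodic}. Those proofs cut along checkerboard surfaces and apply the inequality of Agol, Storm and Thurston \cite{ast}. That is sharp for these two links because their checkerboard surfaces are totally geodesic, but it loses volume in general. Kwon proved an analogue for fully augmented links \cite{kwon}, where totally geodesic surfaces are again available.

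The corresponding statement for $\log\det(K_i)/\Cr(K_i)$ is due to Champanerkar and Kofman \cite{ck:det}.

\subsection{Averaged estimates}
Our starting point is the work of Lackenby and Purcell on cusp volume \cite{lp}. They pleat both checkerboard surfaces of a diagram with $n$ crossings. The surfaces have total area at most $2\pi n$, while their boundaries meet $2n$ times on the cusp. By comparing these quantities they find many short arcs, without bounding the length of any particular arc.

We apply the same two counts to simplices. The area count shows that the simplices of a nearly optimal fundamental cycle are, on average, short as measured by the diagram. Such a cycle barely notices a sparse random cut in the diagram. The $2n$ intersection points then let us read off volume on the cusp, one crossing at a time.

In \cite{lp}, the short arcs might all lie in a few twist regions, and twisted surfaces are used to prevent this. The parallel difficulty here is that a few simplices might carry much of the total length. We deal with it by cutting along a random family of lifts of the checkerboard surfaces. We do not use the cusp area bound of \cite{lp} itself.

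\subsection{Organization}
Section~\ref{sec:short} constructs a cycle whose simplices have bounded average size. Section~\ref{sec:cut} improves this to a bound on the fourth moment. Section~\ref{sec:volume} deduces a volume inequality, Theorem~\ref{thm:inequality}, and from it the three theorems above. Throughout, $C$ is a universal constant that may change from line to line.

\section{Checkerboard surfaces and short simplices}\label{sec:short}

Fix an admissible diagram with $n$ crossings, and let $M$ be the link complement.

\subsection{The dual square complex}
Let $X$ be the complex dual to the union of the two checkerboard surfaces, known as the Dehn complex. It has a top and a bottom vertex, and an edge from top to bottom for each region. For each crossing it has a square, attached along $F_1F_2^{-1}F_3F_4^{-1}$. Let $G=\pi_1X$, and let $\tX$ be the universal cover.

For a diagram on $S^2$, $G=\pi_1M$. For a diagram on $T^2$, $G$ is obtained from $\pi_1M$ by killing the groups of the two ends of $T^2\times(-1,1)$. Let $\widehat M$ be the cover of $M$ with deck group $G$. Then $\tX$ is dual to the preimage of the surfaces in $\widehat M$. Its hyperplanes, which we call \emph{walls}, correspond to the lifts of the two surfaces. Walls are trees, they come in two colours, and walls of one colour are disjoint.

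The surfaces cut the torus around each link component into quadrilaterals. The dual is a torus $T_j$ tiled by squares, four at each vertex, with a natural map to $X$. Each crossing gives one square on its overstrand and one on its understrand, so the $T_j$ have $2n$ squares in all. Orient the $T_j$ as boundary components of the link exterior.

The following lemma goes back to Weinbaum \cite{weinbaum}; see also \cite[Chapter~II.5]{bh}.

\begin{lemma}\label{lem:npc}
The complex $\tX$ is CAT(0), and the universal cover of $T_j$ embeds in it as a convex plane $\Pi_j$.
\end{lemma}

\begin{proof}
Each edge of the diagram is over at one end and under at the other. So it gives exactly one corner of a square at each vertex of $X$. Both vertex links are therefore the dual graph of the diagram. This graph is simple and bipartite, so $X$ is nonpositively curved. A vertex link of $T_j$ maps onto the $4$--cycle around a crossing, which is an induced subgraph. Hence $T_j\to X$ is a local isometry.
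\end{proof}

Subdivide each square into four \emph{small squares}, so that the walls become subcomplexes. Let $V$ be the original vertex set of $\tX$, and $V'$ the new one. Distance is measured along edges, with original edges of length one.

A \emph{simplex} $\sigma$ is a tuple of at most four points of $V'$. Its \emph{size} $|\sigma|$ is one plus its diameter. Its \emph{hull} $H(\sigma)$ is the smallest convex subcomplex containing it. We use the following standard facts about CAT(0) square complexes \cite{sageev}. The distance between points of $V$ is the number of walls separating them. A hull is contractible, contains all geodesic edge paths between its vertices, and has at most $C|\sigma|^2$ cells. An edge loop of length $k$ bounds a disc of at most $Ck^2$ squares.

For $x,y\in V'$, choose a geodesic edge path $\gamma(x,y)$, using original edges when $x,y\in V$. Since $G$ is torsion free and acts freely, we may make this choice equivariant, with $\gamma(y,x)$ the reverse of $\gamma(x,y)$. A triangle $\tau=(x,y,z)$ then determines the loop $\gamma(x,y)\gamma(y,z)\gamma(z,x)$. As $\tX$ is contractible and $2$--dimensional, this loop bounds a unique $2$--chain $\Fill(\tau)$ of small squares. It lies in $H(\tau)$ and has $\ell^1$ norm at most $C|\tau|^2$. By uniqueness,
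\begin{equation}\label{eq:fill}
\Fill(\partial\sigma)=0 \quad\text{for every $3$--simplex }\sigma.
\end{equation}

\subsection{Pleating}
The checkerboard surfaces are essential, by \cite{mt} on $S^2$ and by \cite{hp} on $T^2$. So each is properly homotopic to a pleated surface made of finitely many ideal triangles, as in \cite[Section~2]{lp}. Their Euler characteristics sum to $2-n$ on $S^2$ and to $-n$ on $T^2$. Thus the pleated surfaces have total area at most $2\pi n$.

Pleated surfaces need not be embedded, so they do not directly define a map to $X$. The next lemma repairs this. It is a combinatorial form of the exchange argument for least area surfaces \cite{fhs}, and is close to a projection constructed by Wright \cite{wright}.

A vertex in $V$ picks out one side of each wall. Let $\Xi$ be the set of choices of sides that differ from such a choice at finitely many walls. The distance between two elements of $\Xi$ is the number of walls at which they differ.

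\begin{lemma}\label{lem:sort}
There is a random $1$--Lipschitz map $\Phi\colon\Xi\to V$, whose law is $G$--equivariant, with the following property. If $H$ is a finite convex subcomplex of the unsubdivided complex $\tX$, and $\xi$ chooses the side containing $H$ for each wall missing $H$, then $\Phi(\xi)\in H$.
\end{lemma}

\begin{proof}
For each pair of walls, define a \emph{move}: if the two chosen sides are disjoint, reverse both, and otherwise do nothing. A move affects at most one of the four choices for the pair, and sends it to the opposite choice. So it is $1$--Lipschitz.

Every $\xi\in\Xi$ admits an $H$ as in the statement. Only moves at pairs of walls crossing $H$ can have any effect, now or later. Add up, over the walls crossing $H$, the number of vertices of $H$ on the chosen side. Disjoint sides of two distinct such walls together miss some vertex of $H$. Hence each effective move increases this sum, and there can be only finitely many. When no effective move remains, the chosen sides intersect pairwise, and so determine a vertex of $H$.

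Give each pair of walls an independent Poisson clock of rate one, and perform its move whenever the clock rings. Let $\Phi(\xi)$ be the vertex eventually reached. For any two elements of $\Xi$ only finitely many clocks matter, so $\Phi$ is almost surely well defined and $1$--Lipschitz.
\end{proof}

Lift the proper homotopies from the surfaces to their pleated images to $\widehat M$. For a generic point $x\in\widehat M$, define $\xi(x)\in\Xi$ as follows. For each wall, take the side containing $x$, and reverse it if the homotopy of the corresponding surface passes over $x$ an odd number of times. Set $\phi(x)=\Phi(\xi(x))$. Then:
\begin{enumerate}
\item[(a)] The distance from $\phi(x)$ to $\phi(y)$ is at most the number of times a generic path from $x$ to $y$ meets the pleated surfaces, counted with multiplicity. Indeed, $\xi$ changes at a wall only when the path crosses its pleated image.
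\item[(b)] On a compact set, $\phi$ takes finitely many values.
\item[(c)] Sufficiently deep in the cusp corresponding to $\Pi_j$, the map $\phi$ takes values in $\Pi_j$. Sufficiently deep in a lift of an end of $T^2\times(-1,1)$, it is constant.
\end{enumerate}
Properties (b) and (c) follow from properness and the last part of Lemma~\ref{lem:sort}. For (c), note that the only walls reversed deep in a cusp are those whose surfaces run out that cusp.

\subsection{Short simplices}
We use finite real alternating chains of simplices, taken modulo a group action. For a chain $z=\sum a_\sigma\sigma$, put
\[ \|z\|_k=\sum|a_\sigma|\,|\sigma|^k. \]

\begin{define}
A \emph{fundamental chain} $(z,b)$ consists of a $3$--chain $z$ modulo $G$ and, for each $j$, a $2$--cycle $b_j$ with vertices in $\Pi_j$, modulo $\pi_1T_j$. We require that $\partial z=\sum b_j$, and that $\Fill(b_j)$ is the fundamental cycle of $T_j$. Write $\|b\|_k=\sum_j\|b_j\|_k$.
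\end{define}

\begin{prop}\label{prop:first}
For each $\epsilon>0$ there is a constant $C_1$, independent of the diagram, with the following property. For every $\theta>0$, there is a fundamental chain with vertices in $V$ such that
\[ \|z\|_0\leq \vol(M)/v_3+\epsilon n,\qquad \|z\|_1\leq C_1n,\qquad \|b\|_1\leq\theta. \]
\end{prop}

\begin{proof}
We use Thurston's smearing construction \cite[Chapter~6]{thurston}. Fix a compact regular tetrahedron in $\HH^3$, with edge length $R$ and volume $v$. Put Haar measure on its isometric copies in $M$, with total mass $\vol(M)/v$, and sign each copy by its orientation. This is a cycle, since each face cancels against the same face of the reflected tetrahedron. It has degree one. We have $\vol(M)\leq4v_3n$, by Lemma~\ref{lem:geometric} below. So we may choose $R$, depending only on $\epsilon$, such that $\vol(M)/v\leq\vol(M)/v_3+\epsilon n$.

Discard the tetrahedra whose centres lie at depth more than $t$ in a cusp. Lift the rest to $\widehat M$, apply $\phi$ to their vertices, integrate, and take the expectation. By (b), the result is a finite chain $z$ modulo $G$. It satisfies the first inequality.

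Each of the six edges is a geodesic segment of length $R$, distributed according to Liouville measure. By Crofton's formula \cite{santalo}, the integral of its number of intersections with a surface of area $a$ is $Ra/(2v)$. So (a) gives
\[ \|z\|_1\leq\|z\|_0+6\pi Rn/v\leq C_1n. \]

Before $\phi$ is applied, the boundary of the truncated chain lies within distance $R$ of the horospherical tori at depth $t$. In each cusp it represents the fundamental class of the torus, since the degree drops from one to zero across it. For large $t$, (c) shows that the ends of $T^2\times(-1,1)$ contribute nothing, and that each link cusp contributes a cycle $b_j$ in $\Pi_j$. Applying $\phi$, averaging and filling is a $\pi_1T_j$--equivariant chain map to the contractible plane $\Pi_j$. It therefore preserves the fundamental class.

Finally, the boundary has mass $O(e^{-2t})$. Each of its edges meets the pleated surfaces $O(e^{t})$ times, as these are vertical deep in the cusp. The implied constants depend on $M$ but not on $t$. So $\|b\|_1\leq\theta$ for large $t$.
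\end{proof}

\section{Cutting long simplices}\label{sec:cut}

A simplex of size $k$ may involve about $k^2$ crossings, so a bound on $\|z\|_1$ is not enough. In this section we prove the following.

\begin{prop}\label{prop:fourth}
For each $\epsilon>0$ there is a constant $C_2$, independent of the diagram, and a fundamental chain such that
\[ \|z\|_0\leq \vol(M)/v_3+\epsilon n,\qquad \|b\|_0\leq\epsilon n,\qquad \|z\|_4+\|b\|_4\leq C_2n. \]
\end{prop}

Fix a small $p>0$, and \emph{select} each wall independently with probability $p$. A \emph{chamber} is the closure of a component of the complement of the selected walls. Chambers are convex, and each small square lies in exactly one. We write $C(p)$ for a constant depending only on $p$.

\begin{lemma}\label{lem:tails}
Let $\sigma$ have vertices in $V$, and fix a point $y\in V'\cap H(\sigma)$. Let $\rho$ be the greatest distance from $y$ to a vertex of $H(\sigma)$ sharing a chamber with $y$. Then $\EE\,\rho^4\leq C(p)$.
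\end{lemma}

\begin{proof}
Classify the walls meeting $H(\sigma)$ by their colour and by how they partition the vertices of $\sigma$. There are at most $14$ classes, and each is linearly ordered by nesting. If $y'$ shares a chamber with $y$, the walls strictly separating them are unselected. In each class, they form a consecutive run starting next to $y$. So $\rho$ is at most $2$ plus a sum of $28$ random variables, each dominated by a geometric variable with parameter $p$.
\end{proof}

\subsection{Triangles}
Let $\tau$ be a triangle with vertices in $V$. Its loop crosses a wall $w$ twice if $w$ separates its vertices, and otherwise not at all. In the first case, let $\alpha_w(\tau)$ be the path in the tree $w$ between the two crossing points. In the second, let it be empty. If $\Fill(\tau)$ is restricted to one side of $w$, the part of its boundary lying in $w$ is $\pm\alpha_w(\tau)$. This is because a $1$--chain in a tree is determined by its boundary.

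Now restrict $\Fill(\tau)$ to a chamber $Q$. Its boundary consists of the parts in $Q$ of the three paths of the loop, and the paths $\pm\alpha_w(\tau)\cap Q$ for the selected walls $w$ bounding $Q$. By convexity, each of these is a single segment. The bounding walls of one colour cut off disjoint half-spaces, so at most three of them separate vertices of $\tau$. Thus there are at most nine segments.

The segments join up into closed oriented \emph{polygons}. A segment of the loop ending on $w$ continues along $\alpha_w(\tau)$, which may be a single point. A segment of $\alpha_w(\tau)$ ending on another selected wall $w'$ continues along $\alpha_{w'}(\tau)$.

For a polygon $P$, replace each side by its \emph{chord}, the $1$--simplex joining its endpoints. Cone the resulting cycle to a corner of $P$, and let $Z(P)$ be the average of these cones over the corners. Note that $Z(P)$ depends only on $P$, and changes sign with its orientation. Define
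\[ \sub(\tau)=\sum_P Z(P), \]
summing over the polygons in all chambers. If no selected wall separates the vertices of $\tau$, then $\sub(\tau)=\tau$.

In $\partial\sub(\tau)$ the chords in walls cancel, leaving the edges of $\tau$ subdivided at the selected walls. So the expectation $\EE\sub$ is an equivariant chain map in degrees at most two. Only finitely many walls affect $\sub(\tau)$, so $\EE\sub(\tau)$ is a finite chain.

\subsection{Tetrahedra}
A triangle may be cut into quadratically many pieces. On the boundary of a tetrahedron, however, all but linearly many cancel.

\begin{lemma}\label{lem:tet}
For each $3$--simplex $\sigma$ with vertices in $V$, there is a random chain $\sub(\sigma)$ with boundary $\sub(\partial\sigma)$ such that
\[ \EE\|\sub(\sigma)\|_0\leq1+Cp|\sigma|,\qquad \EE\|\sub(\sigma)\|_4\leq C(p)|\sigma|. \]
\end{lemma}

\begin{proof}
At most $3|\sigma|$ walls separate vertices of $\sigma$. Let $J$ be the number of these that are selected, so $\EE J\leq3p|\sigma|$. If $J=0$, put $\sub(\sigma)=\sigma$. Suppose $J\geq1$.

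For each separating wall $w$, let $Y_w$ be the union of the paths $\alpha_w(\tau)$ over the four faces $\tau$. It is the subtree of $w$ spanned by the at most four points where the six edge paths of $\sigma$ cross $w$. So it has at most two branch points. These are midpoints of original edges, and lie on no other wall. By \eqref{eq:fill},
\begin{equation}\label{eq:alpha}
\sum_\tau\pm\,\alpha_w(\tau)=0
\end{equation}
as a $1$--chain. Call a chamber \emph{active} if it meets one of the six edge paths, or contains a branch point of $Y_w$ for some selected $w$. There are at most $6(J+1)+4J\leq16J$ active chambers. Let $u_Q$ be the contribution of the chamber $Q$ to $\sub(\partial\sigma)$.

\medskip
\noindent{\bf Claim.} If $Q$ is not active, then $u_Q=0$.
\medskip

All sides of polygons in $Q$ lie in walls. For a selected wall $w$, the set $Y_w\cap Q$ contains no branch point and no point of the six edge paths. So it is an arc or is empty, and each $\alpha_w(\tau)$ either contains it or misses it. It follows that a polygon in $Q$ is determined by any one of its sides: the next side is $Y_{w'}\cap Q$, where $w'$ is the other wall through the endpoint. Thus polygons from different faces either coincide up to orientation or share no side. By \eqref{eq:alpha}, each occurs with total coefficient zero. This proves the claim.

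\medskip
Now let $Q$ be active, and let $w$ be a selected wall that bounds $Q$ and separates vertices of $\sigma$. There are at most eight such walls. By \eqref{eq:alpha}, the chords of the segments $\pm\alpha_w(\tau)\cap Q$ form a $1$--cycle $e_{w,Q}$ with at most four terms. The chords along the six edge paths cancel, so
\[ \partial u_Q=\sum_w e_{w,Q}. \]
If $Q'$ is the chamber across $w\cap Q$, then $e_{w,Q'}=-e_{w,Q}$. As in the claim, this cycle is zero unless both chambers are active.

Cone each $e_{w,Q}$ to one of its vertices, making the same choice for $Q$ and $Q'$. Subtracting these cones from $u_Q$ gives a $2$--cycle with vertices in $H(\sigma)\cap Q$, whose $\ell^1$ norm is at most $C$. Cone this cycle to one of its vertices, and let $\sub(\sigma)$ be the sum of the resulting $3$--chains over the active chambers. The cones on the $e_{w,Q}$ cancel in pairs, so the boundary is $\sub(\partial\sigma)$. Also $\|\sub(\sigma)\|_0\leq CJ$, which gives the first inequality.

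Consider the vertices of the six edge paths and the branch points of all the trees $Y_w$. These are at most $C|\sigma|$ points, and they do not depend on the selection. Every active chamber contains one of them, and each lies in at most two chambers. Lemma~\ref{lem:tails} now gives the second inequality, including the contribution from the case $J=0$.
\end{proof}

\subsection{The cusp}

\begin{proof}[Proof of Proposition~\ref{prop:fourth}]
Take $(z,b)$ from Proposition~\ref{prop:first}, with $\epsilon/2$ in place of $\epsilon$. Choose a representative for each simplex of $z$, and set $z'=\EE\sub(z)$ and $b_j'=\EE\sub(b_j)$. Then $\partial z'=\sum b_j'$. By convexity, $b'_j$ lies in $\Pi_j$. It is a cycle with the same filling as $b_j$, since $\Fill$ and $\Fill\circ\,\EE\sub$ are equivariant chain maps to a contractible plane that agree in degree zero. So $(z',b')$ is a fundamental chain. By Lemma~\ref{lem:tet},
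\[ \|z'\|_0\leq\|z\|_0+CpC_1n,\qquad \|z'\|_4\leq C(p)C_1n. \]

It remains to estimate $b'$. Distinct lines in $\Pi_j$ belong to distinct walls, so they are selected independently. Almost surely they cut $\Pi_j$ into rectangles. For a small square $s$ in $\Pi_j$, put $U(s)=Z(\partial R)$ if $s$ is the lower left square of such a rectangle $R$, and $U(s)=0$ otherwise. This is nonzero only when the lower left corner of $s$ lies on two selected walls. Since $\|Z(\partial R)\|_0\leq2$, summing over the small squares of all the $T_j$ gives
\begin{equation}\label{eq:rect}
\sum_s\EE\|U(s)\|_0\leq4p^2n,\qquad \sum_s\EE\|U(s)\|_4\leq C(p)n.
\end{equation}

Let $\tau$ be a triangle in $\Pi_j$ with vertices in $V$. Its loop crosses each wall at most twice, so each coefficient $\Fill(\tau)_s$ is $0$ or $\pm1$. The coefficients are constant on any rectangle missing the loop. Hence
\[ \sub(\tau)=\sum_s\Fill(\tau)_s\,U(s)+e(\tau), \]
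where $e(\tau)$ has at most $C$ terms, with bounded coefficients, for each rectangle meeting the loop. The side lengths of the rectangle containing a given point have geometric tails, so $\EE\|e(\tau)\|_4\leq C(p)|\tau|$.

Sum over the triangles of $b_j$. Each small square of $T_j$ has coefficient one in $\Fill(b_j)$. So $b'$ equals $\sum_s\EE U(s)$, up to an error whose norm $\|\cdot\|_4$ is at most $C(p)\theta$. Choose $p$ so that $CpC_1\leq\epsilon/2$ and $4p^2\leq\epsilon/2$, and then take $\theta$ small. By \eqref{eq:rect}, $(z',b')$ has the required properties.
\end{proof}

\section{Bounding volume}\label{sec:volume}

A representation of $\pi_1M$ has volume at most $\vol(M)$. We now show that this remains nearly true when a few relations of the Dehn presentation fail.

\subsection{Labellings}
For four points of $\overline{\HH}{}^3=\HH^3\cup\partial\HH^3$, let $\vol$ denote the signed volume of the tetrahedron they span. This is an invariant cocycle, bounded by $v_3$. So a simplicial $2$--cycle with vertices in $\overline{\HH}{}^3$ \emph{encloses} a well-defined signed volume, computed by coning it to any point.

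\begin{define}
A \emph{labelling} consists of a point $o\in\overline{\HH}{}^3$ and an element $g_F\in\mathrm{PSL}_2(\mathbb C)$ for each region $F$. At a crossing $c$, write $g_k=g_{F_k}$. The labelling is \emph{flat} at $c$ if either
\begin{enumerate}
\item $g_1g_2^{-1}g_3g_4^{-1}=1$, and $g_1g_2^{-1}$ and $g_4g_1^{-1}$ are parabolic, with fixed points $q_+$ and $q_-$ respectively; or
\item all four $g_k$ are trivial, in which case we set $q_+=q_-=o$.
\end{enumerate}
At a flat crossing, put $(x_0,x_1,x_2,x_3)=(o,\ g_1o,\ g_1g_2^{-1}o,\ g_4o)$ and
\[ \oct(c)=\sum_{k\in\ZZ/4}\vol(q_+,q_-,x_k,x_{k+1}). \]
\end{define}

Shifting the list of regions by two moves this configuration by an isometry, so $\oct(c)$ is well defined. It depends only on $o$ and the four labels at $c$, and $|\oct(c)|\leq4v_3$.

\begin{lemma}\label{lem:geometric}
An admissible diagram on $S^2$ has an everywhere flat labelling, with any prescribed $o\in\HH^3$, such that $\sum_c\oct(c)=\vol(M)$. For an admissible diagram on $T^2$, its lift to the plane has an everywhere flat labelling with $o=\infty$, such that $\oct$ is periodic and sums to $\vol(M)$ over a fundamental domain.
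\end{lemma}

\begin{proof}
Cone each square of $X$ to the ends of $M$ at its overstrand and understrand. This gives D.~Thurston's decomposition into one octahedron per crossing (see \cite{weeks}). On $T^2$, the two vertices of $X$ are the ends of $T^2\times(-1,1)$. Cut each octahedron into four tetrahedra around its crossing arc, and straighten. The straightening map has degree one, so the signed volumes sum to $\pm\vol(M)$.

Choose frames for $\HH^3$ above and below the projection sphere or plane, in which the corresponding vertex is $o$. Let $g_F$ be the holonomy of the path through $F$. Then $g_1g_2^{-1}$ and $g_4g_1^{-1}$ are meridians of the overstrand and understrand, and $\oct(c)$ is the signed volume of the straightened octahedron. Reversing the orientation of $\HH^3$, if necessary, fixes the sign.
\end{proof}

\begin{lemma}\label{lem:random}
For each $\epsilon>0$ there is a $\delta>0$ with the following property. Suppose an admissible diagram has a random labelling that is flat outside a random set $S$ of crossings. If each crossing lies in $S$ with probability at most $\delta$, then
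\[ \Big|\,\EE\sum_{c\notin S}\oct(c)\Big|\leq\vol(M)+\epsilon n. \]
\end{lemma}

\begin{proof}
Fix $S$ and the labelling for the moment. They define a flat $\overline{\HH}{}^3$--bundle over $X$ minus the open squares of $S$. Mark a point in the fibre over each vertex of the subdivision. At the two original vertices use $o$, at the midpoint of an edge use the point carried from its top end, and at the centre of a square use $q_+$.

Call a convex subcomplex of $\tX$ \emph{clean} if it misses the lifts of the open squares of $S$. The bundle is trivial over a clean subcomplex. So its vertices map to $\overline{\HH}{}^3$, uniquely up to isometry.

For $x,y\in V'$, choose a simplicial $2$--chain $\fan(x,y)$ on the vertices of $\gamma(x,y)$, with boundary $\gamma(x,y)-(x,y)$, by coning to an endpoint. Do this equivariantly and antisymmetrically. Split each small square into two triangles along its diagonal through the centre of the original square. Then for each triangle $\tau$,
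\[ \Fill(\tau)-\fan(\partial\tau)-\tau \]
is a simplicial $2$--cycle in $H(\tau)$. If $H(\tau)$ is clean, let $\beta(\tau)$ be the volume it encloses. Otherwise put $\beta(\tau)=0$. This defines a $G$--invariant cochain with $|\beta(\tau)|\leq C|\tau|^2$.

If $\sigma$ is a $3$--simplex with clean hull, then \eqref{eq:fill} shows that $\beta(\partial\sigma)$ is the volume enclosed by $-\partial\sigma$. So $|\beta(\partial\sigma)|\leq v_3$. The hull fails to be clean with probability at most $C\delta|\sigma|^2$. Hence
\begin{equation}\label{eq:inside}
\EE|\beta(\partial\sigma)|\leq v_3+C\delta|\sigma|^4.
\end{equation}

We next compute $\beta$ on $\Pi_j$. Give each square of $\Pi_j$ not lying over $S$ an \emph{apex}, namely $q_+$ on an overstrand and $q_-$ on an understrand. Adjacent squares of $T_j$ come from the two ends of an edge of the diagram. Both contain the meridian that passes through the two regions beside this edge. If its holonomy is parabolic, both apexes are its fixed point. Otherwise all the labels involved are trivial, and both apexes are $o$. So the apex is constant on any clean rectangle of squares.

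For a small square $s$ of $\Pi_j$, let $\kappa(s)$ be the signed volume of the cone on $s$ from its apex, or $0$ if $s$ lies over $S$. Summing over the small squares of all the $T_j$ gives
\begin{equation}\label{eq:kappa}
\sum_s\kappa(s)=\pm\sum_{c\notin S}\oct(c),
\end{equation}
where the sign depends only on orientation conventions. Indeed, the cone on the overstrand is degenerate, and the cone on the understrand consists of the four tetrahedra defining $\oct(c)$.

For a simplex $\tau$ in $\Pi_j$, let $H^+(\tau)$ be the rectangle formed by the original squares of $\Pi_j$ that meet $H(\tau)$. If $H^+(x,y)$ is clean, let $\lambda(x,y)$ be the volume of the cone on $\fan(x,y)$ from the apex. Otherwise put $\lambda(x,y)=0$. When $H^+(\tau)$ is clean, we can compute $\beta(\tau)$ by coning to the apex $q$, and we obtain
\[ \beta(\tau)=\kappa(\Fill\tau)-\lambda(\partial\tau)-\vol(q,\tau). \]
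Hence, as in \eqref{eq:inside},
\begin{equation}\label{eq:cusp}
\EE\big|\beta(\tau)-\kappa(\Fill\tau)+\lambda(\partial\tau)\big|\leq v_3+C\delta|\tau|^4.
\end{equation}

Now take $(z,b)$ from Proposition~\ref{prop:fourth}, with $\epsilon/(4v_3)$ in place of $\epsilon$. We have $\beta(\partial z)=\sum\beta(b_j)$ and $\lambda(\partial b_j)=0$. Also, $\sum\kappa(\Fill b_j)$ is the left side of \eqref{eq:kappa}. So \eqref{eq:inside} and \eqref{eq:cusp} give
\begin{align*}
\Big|\,\EE\sum_{c\notin S}\oct(c)\Big|
&\leq v_3\big(\|z\|_0+\|b\|_0\big)+C\delta\big(\|z\|_4+\|b\|_4\big)\\
&\leq\vol(M)+\epsilon n/2+C\delta C_2n.
\end{align*}
Take $\delta=\epsilon/(2CC_2)$.
\end{proof}

\begin{theorem}\label{thm:inequality}
For each $\epsilon>0$ there is an $r$ with the following property. If a labelling of an admissible diagram with $n$ crossings is flat outside a set $A$, then
\[ \Big|\sum_{c\notin A}\oct(c)\Big|\leq\vol(M)+\epsilon n+4v_3|N_r(A)|. \]
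\end{theorem}

\begin{proof}
Take an integer $r\geq1/\delta$, with $\delta$ from Lemma~\ref{lem:random}. Call two regions adjacent if they share a crossing. Let $d(F)$ be the distance from $F$ to the set of regions incident to $A$. Choose $t\in\{1,\dots,r\}$ uniformly, and replace $g_F$ by the identity whenever $d(F)<t$.

The new labelling is flat except at crossings that have one region with $d=t-1$ and another with $d=t$. The values of $d$ at a crossing differ by at most one, so each crossing is exceptional for at most one $t$. The labels at crossings outside $N_r(A)$ are unchanged. At every other flat crossing, $\oct$ is unchanged or becomes zero. Now apply Lemma~\ref{lem:random}.
\end{proof}

\subsection{Comparing diagrams}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Take the labelling for $K'$ from Lemma~\ref{lem:geometric}. Transfer it to the corresponding regions of $K$, and label any other regions arbitrarily. The result is flat outside $A$, with the same values of $\oct$. By Theorem~\ref{thm:inequality},
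\[ \vol(K')-4v_3|A'|\leq\vol(K)+\epsilon n+4v_3|N_r(A)|. \]
Now exchange the roles of $K$ and $K'$.
\end{proof}

The same proof applies to finite disjoint unions of diagrams on $S^2$, with volumes and crossing numbers added. One uses the same point $o$ throughout, and applies Theorem~\ref{thm:inequality} to each component.

For Theorem~\ref{thm:local}, we need a theorem of Newman and Sohler \cite{ns}; see also Elek \cite{elek}. For planar graphs, it states the following. Given $d$ and $\eta>0$, there are $s$ and $\eta'>0$ such that, for large $N$, any two planar graphs with $N$ vertices and degrees at most $d$, whose distributions of balls of radius $s$ are within $\eta'$ in total variation, can be made isomorphic by changing at most $\eta N$ edges.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Fix $\epsilon$, and take $r$ from Theorem~\ref{thm:stable}. For large $i$ and $k$, compare $\Cr(K_k)$ copies of the diagram of $K_i$ with $\Cr(K_i)$ copies of the diagram of $K_k$. Each union has $n=\Cr(K_i)\Cr(K_k)$ crossings.

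By local convergence, there is an $m$, independent of $i$ and $k$, such that all but $\epsilon n$ crossings $c$ satisfy $|N_{2r}(c)|\leq m$. If such a $c$ is within $r$ of a crossing $a$, then $|N_r(a)|\leq m$. So every set $A$ satisfies
\[ |N_r(A)|\leq\epsilon n+m|A|. \]
Likewise, there is a $d$ such that at most $\epsilon n/(2m)$ crossings meet a region with more than $d$ sides. Delete these regions and crossings.

Encode what remains as a planar graph of bounded degree. It has a vertex for each region, and a copy of a fixed finite graph for each crossing, attached so as to record the list $F_1,\dots,F_4$ up to a shift by two. Add isolated vertices to make the two graphs the same size. Their distributions of balls of any fixed radius approach each other as $i,k\to\infty$. By the theorem of Newman and Sohler, for large $i$ and $k$ the two unions agree outside sets $A,A'$ of size at most $\epsilon n/m$. Apply Theorem~\ref{thm:stable} to the unions and divide by $n$. This gives
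\[ \left|\frac{\vol(K_i)}{\Cr(K_i)}-\frac{\vol(K_k)}{\Cr(K_k)}\right|\leq(1+16v_3)\,\epsilon, \]
so the sequence is Cauchy.
\end{proof}

\subsection{Biperiodic links}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\nu=\vol(L)/\Cr(L)$ and $n_i=\Cr(K_i)$. Fix $\epsilon$, take $r$ from Theorem~\ref{thm:inequality}, and let $m$ be large. Constants implied by $O(\cdot)$ depend only on $\LL$.

Partition the crossings of $\LL$ into \emph{blocks}, each an $m\times m$ array of fundamental domains. The \emph{core} of a block consists of the crossings $c$ for which $N_1(c)$ lies in the block. Different cores share no region, and each core embeds, with its regions, in the diagram of $L_m$. Only $O(rm)$ crossings of a block lie within distance $r$ of a crossing outside its core.

Fix a finite connected subgraph containing a block and its neighbours, and translate it to each block. Call a block \emph{good} if this subgraph lies in $G_i$. By F\o lner convergence, good blocks contain all but $o(n_i)$ crossings of $K_i$. An alternating choice of crossings on a connected graph is unique up to mirror image. So on each good core, the diagram of $K_i$ agrees with that of $\LL$ or of its mirror image. Both have the same value of $\nu$.

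For the lower bound, label the regions of each good core using Lemma~\ref{lem:geometric}, applied to $\LL$ or its mirror image as appropriate. Label the other regions arbitrarily, and let $A$ be the complement of the good cores. Then
\[ \sum_{c\notin A}\oct(c)=\big(\nu+O(1/m)+o(1)\big)n_i,\qquad |N_r(A)|\leq\big(O(r/m)+o(1)\big)n_i. \]
Theorem~\ref{thm:inequality} for $K_i$ gives
\[ \liminf_{i\to\infty}\vol(K_i)/n_i\geq\nu-\epsilon-O(r/m). \]

For the upper bound, take the labelling of $K_i$ from Lemma~\ref{lem:geometric}. Transfer its restriction to one good core to $L_m$, or to the mirror image of $L_m$. Since $\vol(L_m)=\nu\Cr(L_m)$, Theorem~\ref{thm:inequality} for $L_m$ shows that the sum of $\oct$ over this core is at most
\[ (\nu+\epsilon)\Cr(L_m)+O(rm). \]
There are at most $n_i/\Cr(L_m)$ good cores, and each remaining crossing contributes at most $4v_3$ to $\vol(K_i)$. Hence
\[ \limsup_{i\to\infty}\vol(K_i)/n_i\leq\nu+\epsilon+O(r/m). \]
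Let $m\to\infty$, and then let $\epsilon\to0$.
\end{proof}

\end{document}
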